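# Koblitz's conjecture for CM elliptic curves up to a polylogarithmic cofactor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E/\mathbf Q$ have complex multiplication. We prove unconditionally that for $\gg X/(\log X)^2$ ordinary primes $p\le X$, the order $\#E(\mathbf F_p)$ is a prime times a cofactor of size at most $(\log p)^C$, where $C$ is absolute. After removing a fixed divisor, the order can be made squarefree with exactly $k$ prime factors, for any sufficiently large fixed $k$. We also sharpen Lee's $P_2$ theorem.

## 1. Introduction

Let $E/\mathbf Q$ have complex multiplication by an order in $K\subset\mathbf C$. The ring of integers $\mathcal O$ of $K$ is a principal ideal domain. By Deuring's theorem [Si, Ch. II, §§9–10], applied if necessary to an isogenous curve, there is a nonzero nonunit $f\in\mathcal O$ with the following property. If $\pi\equiv1\pmod f$ and $p=|\pi|^2$ is a large rational prime, then $p$ is ordinary and
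$$\#E(\mathbf F_p)=|\pi-1|^2.\tag{1.1}$$
We take $f$ divisible by every prime of norm $2$, and put $n_p=\#E(\mathbf F_p)/|f|^2$. For $y^2=x^3-x$ we take $f=2+2i$, so that $n_p=\#E(\mathbf F_p)/8$.

### Previous results

Koblitz's conjecture [Ko], as refined by Zywina [Z], predicts that $\#E(\mathbf F_p)$ is a suitable fixed integer times a prime for $\asymp X/(\log X)^2$ ordinary primes $p\le X$.

Cojocaru [Coj] obtained orders with at most five prime factors. Iwaniec and Jiménez Urroz [IJ, J] stated results with two prime factors, but Xie [X] found a gap in the proofs. Lee [Lee] repaired it for $y^2=x^3-x$. He proved that for $\gg X/(\log X)^2$ primes $p\le X$ with $p\equiv5\pmod 8$, the integer $n_p$ is squarefree and has at most two prime factors, each at least $X^{1/8}$.

Lee's theorem gives a subgroup of prime order and index $O(p^{1/2})$, whereas the conjecture asks for bounded index. I know of no earlier unconditional result for a fixed curve that gives index $p^{o(1)}$ at infinitely many ordinary primes, or that prescribes the exact number of prime factors.

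### New results

**Theorem 1.** *There are absolute constants $k_0$ and $C$ such that the following hold for every CM elliptic curve $E/\mathbf Q$ and all sufficiently large $X$.*

*(a) For each fixed $k\ge k_0$, there are $\gg_{E,k}X/(\log X)^2$ ordinary primes $p\le X$ for which $n_p$ is a squarefree integer with exactly $k$ prime factors and*
$$n_p=rq,\qquad q\text{ prime},\qquad r\le(\log p)^{Ck}.$$

*(b) Uniformly for $(\log X)^C\le I\le X$, the number of ordinary primes $p\le X$ for which $E(\mathbf F_p)$ has a subgroup of prime order and index at most $I$ is*
$$\asymp_E\frac{X\log I}{(\log X)^2}.$$

Thus the index drops from $p^{1/2}$ to a power of $\log p$, with no loss in the order of magnitude of the count. Bounded index remains open.

Since $k_0$ is large, Theorem 1 does not formally contain the $P_2$ theorem. The next result does contain it. Its proof is classical, and its form follows the refinement of Chen's theorem by Li and Liu [LL].

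**Theorem 2.** *For every CM elliptic curve $E/\mathbf Q$, there are $\gg_E X/(\log X)^2$ ordinary primes $p\le X$ for which $n_p$ is either a prime exceeding $X^{1/8}$, or a product $rq$ of two primes with $X^{1/8}\le r\le q^{60/61}$.*

For $y^2=x^3-x$, the primes constructed for Theorems 1(a) and 2 satisfy $p\equiv5\pmod8$. Indeed, $\pi=1+(2+2i)(y_1+iy_2)$ with $n_p=y_1^2+y_2^2$ odd, and $p=1+4(y_1-y_2)+8n_p$.

### Method and credit

Theorem 1 rests on a Hardy–Littlewood formula for prime pairs $h,\,1+ah$ in $\mathcal O$, averaged over polylogarithmically many $a$ (Theorem 3).

Over $\mathbf Z$, bilinear estimates of this kind originate in OpenAI's work on $p-1$ [OA]. Hughes [Hug] developed them further, proving averaged prime-pair formulas and reaching cofactors of polylogarithmic size. See [Hug] also for related work of Lü–Wang–Wu and Lichtman. Those papers concern shifted rational primes, so they do not apply to (1.1).

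From [OA] I take the reduction to a determinant equation, its division into major and minor arcs, the padding by auxiliary primes, the removal of thin lattices, and the view of divisibility as a random line. The major arcs follow the strategy of Matomäki and Radziwiłł [MR].

The central operator bound is proved differently. Our cofactors have one distinguished prime factor. Their other prime factors are so small that all congruence data modulo them can be frozen. What remains is a random restriction of a deterministic matrix, in the spirit of Bourgain and Tzafriri [BT], and the matrix Chernoff inequality bounds it. No result of [OA] or [Hug] is assumed.

## 2. Notation and tools

In §§2–6, $x$ is large and $L=\log x$. Summation variables lie in $\mathcal O$, and $z\sim M$ means $M<|z|\le2M$. For an ideal $\mathfrak a$, we write $|\mathfrak a|$ for the absolute value of a generator, so its norm is $|\mathfrak a|^2$. The functions $\mu,\varphi,\tau,\Lambda$ are the usual functions of ideals, with $\Lambda(\mathfrak p^i)=\log|\mathfrak p|^2$. Let $w_K=|\mathcal O^\times|$.

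Implied constants may depend on all fixed parameters and are ineffective. We write $A\lessapprox B$ if $A\ll L^{c}B$ with an **absolute** exponent $c$. In particular, $c$ never depends on $k$.

We use the standard moment bounds for $\tau$, together with
$$\sum_{|h|\le H}\tau(1+ah)^2\lessapprox H^2\qquad(H\ge x^{2/3},\ 1<|a|\ll x/H).\tag{2.1}$$
To prove this, merge factors of $y$ to write it as a product of at most three factors, each either prime or of absolute value at most $|y|^{1/2}$. This gives $\tau(y)^2\ll\sum_{\mathfrak d\mid y,\,|\mathfrak d|\le|y|^{1/2}}\tau(\mathfrak d)^6$. Now count $h$ in residue classes.

The unitary characters of $\mathbf C^\times$ are $\chi(z)=\exp(i\Re(\nu\log z))$ with $\nu\in\mathbf R+i\mathbf Z$. Put $\|\chi\|=|\nu|$, let $d\chi$ be Lebesgue measure times counting measure, and write $\hat c(\chi)=\sum_yc(y)\chi(y)$.

We quote the following results.

**(T1) The large sieve in two dimensions** (see [Hux, I]). For $\delta$-separated points $\theta_i\in\mathbf R^2/\mathbf Z^2$, with $\delta\le1\le U$,
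$$\sum_i\Big|\sum_{n\in\mathbf Z^2,\,|n|\le U}c_n\exp(2\pi i\,n\cdot\theta_i)\Big|^2\ll(U+\delta^{-1})^2\|c\|_2^2.$$
The points $\log y$ with $0<|y|\le U$ are $\gg1/U$ apart. So for $c$ supported on such $y$, the corresponding mean value theorem reads
$$\int_{\|\chi\|\le T}|\hat c(\chi)|^2d\chi\ll(T^2+U^2)\|c\|_2^2.\tag{2.2}$$

**(T2) Huxley's Bombieri–Vinogradov theorem** [Hux, III]. For fixed $A,\varepsilon>0$,
$$\sum_{|\mathfrak d|^2\le H^{1-\varepsilon}}\max_{(c,\mathfrak d)=1}\max_{H'\le2H}\Big|\sum_{\substack{0<|h|\le H'\\h\equiv c\ (\mathfrak d)}}\Lambda(h)-\frac{w_KH'^2}{\varphi(\mathfrak d)}\Big|\ll\frac{H^2}{(\log H)^A}.$$

**(T3) Coleman's zero-free region** [Col, Theorem 2]. Let $\lambda$ be a Hecke character modulo $j$ of angular frequency at most $V$, where $V$ is large. Its $L$-function $\mathsf L(s,\lambda)$ has no zero with $|\Im s|\le V$ and
$$\Re s\ge1-c_K/\max\{\log|j|,\ (\log V)^{2/3}(\log\log V)^{1/3}\},$$
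apart from a possible real zero $\beta$ when $\lambda$ is real. Siegel's bound $1-\beta\gg_\varepsilon|j|^{-\varepsilon}$ holds for that zero [Fo].

**(T4) Van der Corput's test** [Ti, Theorems 5.9–5.13]. Let $h\ge2$ and $J=2^{h-1}$. If $\phi$ is real and $\lambda\le|\phi^{(h)}|\le B\lambda$ on an interval of length $\ell\ge1$, then, summing over its rational integers,
$$\sum\exp(i\phi(n))\ll B^{2/J}\ell\lambda^{1/(2J-2)}+\ell^{1-2/J}\lambda^{-1/(2J-2)}.$$

**(T5) The matrix Chernoff inequality** (a consequence of [Tr, Theorem 1.1]). Let $X_i$ be independent positive semidefinite $n\times n$ matrices with $\|X_i\|\le B$, and let $u>0$. Outside an event of probability at most $n\exp(-u)$,
$$\Big\|\sum X_i\Big\|\le8\Big\|\sum\mathbb EX_i\Big\|+uB.$$

Matrix norms are operator norms. We also use Schur's test: $\|T\|^2$ is at most the largest absolute row sum times the largest absolute column sum.

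**Lemma 1.** *Fix $A$. Let $|\omega|\le1$ be periodic modulo $j$, where $0<|j|\le L^A$. For $x^{1/5}\le M\le x$ and $\|\chi\|\le x^2$,*
$$\sum_{m\sim M}\mu(m)\omega(m)\chi(m)\ll M^2L^{-A}.$$

*Proof.* Factor out $\gcd(m,j)$. Since $m$ is squarefree, the remaining variable is coprime to $j$, and we expand $\omega$ in multiplicative characters modulo $j$. Each resulting sum either vanishes on summing over units, or is a sum of $\mu(\mathfrak m)\lambda(\mathfrak m)|\mathfrak m|^{it}$. Here $\lambda$ is a Hecke character modulo $j$ of frequency at most $x^2$, and $|t|\le x^2$. By Perron's formula it suffices to prove
$$1/\mathsf L(s,\lambda)\ll L^{O(1)}\qquad(\Re s\ge1-L^{-4/5},\ |\Im s|\le2x^2).\tag{2.3}$$

This is immediate if $\lambda$ is principal and $|\Im s|\le1$. Otherwise put $\delta=L^{-3/4}$ and $\delta'=L^{-4/5}$, and consider discs centred at $1+\delta+i\Im s$. By (T3), the disc of radius $2\delta$ is free of zeros, and $\log|\mathsf L|\le O(L)$ on it. Borel–Carathéodory gives $\log\mathsf L\ll L$ at radius $3\delta/2$. The Euler product gives $\log\mathsf L\ll\log L$ for $\Re s\ge1+\delta'$, and hence at radius $\delta-\delta'$. The three circles theorem now gives
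$$\log\mathsf L\ll(\log L)L^{O(\delta'/\delta)}\ll\log L$$
at radius $\delta+\delta'$. This proves (2.3). ∎

**Lemma 2.** *Let $|\beta|\le1$ be supported on $n\sim N$, where $N\ge x^{1/5}$. If $\mathcal E\subset\{\|\chi\|\le x^{11/10}\}$ has measure at most $x^{1/3000}$, then $\int_{\mathcal E}|\hat\beta|^2d\chi\ll N^4$.*

*Proof.* Let $W\ge0$ be a fixed smooth majorant of $1_{[1,2]}$ supported in $[1/2,3]$. By duality and Schur's test (the Halász–Montgomery argument), it suffices to prove
$$\sum_nW(|n|/N)\chi(n)\ll N^2(1+\|\chi\|)^{-3}+N^{2-1/504}\qquad(\|\chi\|\le N^6).$$
If $\|\chi\|\le N^{1/2}$, replace the sum by an integral, with error $O(N^{3/2})$, and integrate by parts.

Otherwise choose $2\le h\le7$ with $N^{h-3/2}<\|\chi\|\le N^{h-1/2}$. Along a horizontal line, the $h$-th derivative of the phase is $\pm(h-1)!\,\Re(\nu n^{-h})$. Put $\epsilon=N^{-1/504}$. The points with $|\Re(\nu n^{-h})|<\epsilon|\nu n^{-h}|$ lie in $O(1)$ sectors of angle $O(\epsilon)$, and contribute $O(\epsilon N^2)$.

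The other points form $O(N)$ horizontal intervals. On each of them (T4) applies with $B\ll1/\epsilon$, $\epsilon N^{-3/2}\ll\lambda\ll N^{-1/2}$ and $J\le64$. After partial summation, each interval contributes $O(\epsilon^{-1}N^{1-1/252})$. ∎

**Lemma 3.** *Let $T$ have at most $n$ rows and at most $n$ columns. Suppose its rows are partitioned into blocks $(p,\ell)$ and its columns into blocks $(q,\ell')$, with coordinate projections $\Pi_{p,\ell}$ and $\Pi'_{q,\ell'}$. Assume*
$$\|T\|\le B_0,\qquad\|\Pi_{p,\ell}T\|,\ \|T\Pi'_{q,\ell'}\|\le B_1,\qquad\|\Pi_{p,\ell}T\Pi'_{q,\ell'}\|\le B_2.$$
*Independently for each $p$ and each $q$, select at most one block, each block having probability at most $\delta$. Let $\Pi,\Pi'$ project onto the selected rows and columns. Outside an event of probability at most $3n^2\exp(-u)$,*
$$\|\Pi T\Pi'\|^2\le64\delta^2B_0^2+16u\delta B_1^2+u^2B_2^2.$$

*Proof.* For a fixed matrix $S$, the matrix $S^*\Pi S$ is a sum over $p$ of independent positive semidefinite matrices. Its expectation is at most $\delta S^*S$. By (T5),
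$$\|\Pi S\|^2\le8\delta\|S\|^2+u\max_{p,\ell}\|\Pi_{p,\ell}S\|^2$$
outside probability $n\exp(-u)$. Apply this to $T$ and to each nonzero $T\Pi'_{q,\ell'}$. Then condition on $\Pi$, and apply the same inequality to $(\Pi T)^*$ and $\Pi'$. ∎

## 3. The determinant estimate

Fix a generator of each prime ideal. In §§3–6.2, the letters $p,q$ denote such generators.

Let $\mathcal Q$ be the set of generators with absolute value in $(L^{1/8},L^{1/4}]$. Let $D_0$ be their product, and let $\mathcal D$ be the set of products of subsets of $\mathcal Q$. Then $\log|D_0|\ll L^{1/2}$. Let $\mathcal S_k(Z)$ consist of the $b\in\mathcal D$ with $b\sim Z$ and exactly $k$ prime factors.

Fix $k\ge1$, and put $\eta=10^{-5}$ and $C_0=10^7$. Assume throughout that
$$L^{C_0k}\le P\le L^{2C_0k},\qquad1\le Z\le L^{k/4},\qquad Y=PZ,\qquad R=P^{\eta/20}.\tag{3.1}$$
Thus $L,Z^8\le R\le P^{10^{-6}}$. Let $\mathcal P$ be the set of generators $p\sim P$.

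**Proposition 4.** *Let $1\le k'\le k$, and let $\mathcal P_1,\mathcal P_2\subset\mathcal P$ be disjoint. Let $M,N\ge x^{1/5}$ with $MN\asymp x$. Let $\xi,\xi',\alpha',\beta,\beta'$ be bounded by $1$. Let $\alpha=\mu\omega$, where $|\omega|\le1$ is periodic modulo a nonzero element of absolute value at most $P$. Then*
$$\Theta:=\sum_{\substack{a,b\in\mathcal S_{k'}(Z)\\(a,b)=1}}\ \sum_{\substack{p\in\mathcal P_1\\q\in\mathcal P_2}}\xi(pb)\xi'(qa)\sum_{\substack{m,r\sim M,\ n,s\sim N\\pbmn-qars=pb-qa}}\alpha(m)\beta(n)\alpha'(r)\beta'(s)\lessapprox x^2P^2Z.$$

The trivial bound is $\lessapprox x^2P^2Z^2$. The proof occupies §§3–5.

Let $d_K$ be the discriminant, and put $\mathbf e(z)=\exp(4\pi i\Re(z/\sqrt{d_K}))$. The additive characters of $\mathcal O$ are $t\mapsto\mathbf e(\theta t)$ with $\theta\in\mathbf C/\mathcal O$. We give this torus measure one.

By Minkowski's theorem, each $\theta$ admits coprime $l,j$ with
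$$0<|j|\le Y/R,\qquad|j\theta-l|\le c_1R/Y,\tag{3.2}$$
where $c_1=c_1(K)$. Let $\mathfrak M$ be the set of $\theta$ for which one can take $|j|\le R$, and let $\mathfrak m$ be its complement. The measure of $\mathfrak M$ is $O(R^4Y^{-2})$.

Fix a smooth $\psi:\mathbf C\to[0,1]$ that equals $1$ on $|z|\le8$ and is supported in $|z|\le9$. Write $t=pbmn-qars$. Since $|pb-qa|\le8Y$,
$$1_{t=pb-qa}=\psi(t/Y)\int_{\mathbf C/\mathcal O}\mathbf e\big(\theta(t-pb+qa)\big)\,d\theta.$$
This splits $\Theta$ as $\Theta_{\mathfrak M}+\Theta_{\mathfrak m}$. The kernel in $\Theta_{\mathfrak m}$ is $\mathcal K(t,pb-qa)$, where
$$\mathcal K(t,t')=\psi(t/Y)\int_{\mathfrak m}\mathbf e(\theta(t-t'))\,d\theta,\qquad|\mathcal K(t,t')|\le1_{t=t'}+O(R^4Y^{-2})1_{|t|\le9Y}.\tag{3.3}$$
We call the two terms of this majorant *exact* and *diffuse*.

## 4. The major arcs

We prove that $\Theta_{\mathfrak M}\lessapprox x^2P^2$.

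Fix $a,b$ and $\theta=l/j+\epsilon\in\mathfrak M$, so that $|j|\le R$ and $\epsilon\ll R/Y$. Also fix $p,m,n$ modulo $j$, which can be done in at most $R^6$ ways. Then $\mathbf e(lbpmn/j)$ is constant. Absorbing the ranges and congruences into the coefficients, we are left with
$$\mathcal I=\sum_yc(y)\Phi(y),\qquad\Phi(z)=\sum_{y'}c'(y')\phi(bz-y'),\qquad\phi(t)=\psi(t/Y)\mathbf e(\epsilon t).$$
Here $c(y)=\sum_{pmn=y}\kappa(p)\alpha(m)\beta(n)$ with $|\kappa|\le1$, and $c'$ collects the terms with $aqrs=y'$. Divisor bounds give $\|c\|_2,\|c'\|_2\lessapprox xP$. Lemma 1 still applies to $\alpha$.

Put $\delta=1/(xP^\eta)$, and let $d^\times z$ be area measure divided by $|z|^2$. Let $\varrho(z)=\delta^{-2}\varrho_0(\delta^{-1}\log z)$, where $\varrho_0\ge0$ is a fixed smooth function of integral one supported in the unit disc. Set $c^*(z)=\sum_yc(y)\varrho(z/y)$.

If $\varrho(z/y)c(y)\ne0$, then $|bz-by|\ll YP^{-\eta}$. Also $\phi$ has Lipschitz constant $O(R/Y)$. Therefore, by Schur's test,
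$$\mathcal I-\int c^*\Phi\,d^\times z\ll RP^{-\eta}\sum_{|by-y'|\le10Y}|c(y)c'(y')|\lessapprox RP^{-\eta}\,YP\,(xP)^2.$$
By Cauchy's inequality, $|\Phi(z)|^2\ll Y^2\sum_{|y'-bz|\le9Y}|c'(y')|^2$. Hence $\int_{|z|\asymp xP}|\Phi|^2d^\times z\lessapprox Y^2P^2$. We claim that
$$\int|c^*|^2d^\times z\lessapprox(xP)^4P^{-2\eta}.\tag{4.1}$$
Granting this, $\mathcal I\lessapprox RP^{-\eta}x^2P^3Y$. Consequently
$$\Theta_{\mathfrak M}\lessapprox Z^4\cdot R^4Y^{-2}\cdot R^6\cdot RP^{-\eta}x^2P^3Y=Z^3R^{-9}x^2P^2\le x^2P^2.$$

By Plancherel's theorem, the left side of (4.1) is
$$\ll\int|\hat\kappa\hat\alpha\hat\beta|^2(1+\delta\|\chi\|)^{-6}d\chi.$$
Put $T_0=xP^{2\eta}$. For $\|\chi\|>T_0$, use $\hat\kappa\ll P^2$ and apply (2.2) to $\hat\alpha\hat\beta$ in dyadic ranges. For $\|\chi\|\le T_0$ with $|\hat\kappa|\le P^{2-3\eta}$, apply (2.2) directly. Each part is $\lessapprox P^{4-6\eta}T_0^2x^2=(xP)^4P^{-2\eta}$.

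Let $\mathcal E$ be the remaining set, and put $h=\lceil\log T_0/\log P\rceil\le L$. By unique factorization, the coefficients of $\hat\kappa^h$ have squared $\ell^2$ norm at most $h!\,|\mathcal P|^h$. Applying (2.2) to $\hat\kappa^h$ gives
$$\operatorname{meas}\mathcal E\ll P^{-(4-6\eta)h}(2P)^{2h}h!\,|\mathcal P|^h\le P^{7\eta h}\le x^{8\eta}.$$
Lemma 2 gives $\int_{\mathcal E}|\hat\beta|^2\ll N^4$, and Lemma 1 gives $\hat\alpha\ll M^2/P$ on $\mathcal E$. So $\mathcal E$ contributes $O(x^4P^2)$, and (4.1) follows.

## 5. The minor arcs

We prove that $\Theta_{\mathfrak m}\lessapprox x^2P^2Z$ for arbitrary coefficients bounded by $1$. By interchanging $m$ with $n$ and $r$ with $s$, we may therefore assume $M\le N$.

For $v=(v_1,v_2)\in\mathcal O^2$, write $d\circ v=(dv_1,v_2)$, and call $v_1/v_2$ the *slope* of $v$. With
$$v=(pm,s),\qquad w=(qr,n),$$
we have $t=\det(b\circ v,a\circ w)$.

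A vector $v$ with $v_2\sim N$ is *bad* if it has a *witness*, meaning a nonzero $u\in\mathcal O^2$ with
$$|u_2|\le NP^{-3/4},\qquad|\det(u,v)|\le P^{1/4}.$$
Otherwise it is *good*. If $v$ is good, then $v/\gcd(v_1,v_2)$ is not a witness, so
$$|\gcd(v_1,v_2)|<2P^{3/4}.\tag{5.1}$$

### 5.1. Bad vectors

**Lemma 5.** *The terms of $\Theta_{\mathfrak m}$ in which $v$ or $w$ is bad contribute $\lessapprox x^2P^2$.*

*Proof.* By symmetry, suppose that $v=(pm,s)$ has a witness $u$. Put $t_0=u_1s-u_2pm$. We have $u_2\ne0$, since otherwise $|t_0|>N$. Thus $y=u_2pm$ satisfies $M<|y|\ll xP^{1/4}$, and $s$ divides $y+t_0\ne0$. The number of bad triples $(p,m,s)$ is therefore
$$\ll\sum_{|t_0|\le P^{1/4}}\sum_y\tau(y)^2\tau(y+t_0)\lessapprox x^2P.$$

*Exact terms.* Fix a bad triple, a witness, and $a,b$. Here $t=pb-qa\ne0$. We show that $q$ has $O(Z^2P^{1/2}L)$ possible values.

If $t_0=0$, then $u$ is parallel to $v$, so $|\gcd(v_1,v_2)|\ge P^{3/4}$. This gcd divides $t$. Hence there are $O(Z^2P^{1/2})$ values of $t$, and $t$ determines $q$.

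If $t_0\ne0$, put $t_1=bu_1n-aqru_2$. The identity $t_1s=tu_2+bt_0n$ gives $t_1\ll ZP^{1/4}$. The equation $t=pb-qa$ gives $mn\equiv1\pmod q$, so $q\mid mt_1-bu_1$. This element is nonzero, for otherwise $m\mid bt_0$, whereas $0<|bt_0|<M$. So each $t_1$ allows $O(L)$ primes $q$.

Given $q$, the equation $(pbm)n-(qas)r=t$ is soluble only if $\gcd(pbm,qas)\mid t$. It then determines $n$ modulo an element of absolute value at least $|qas|/|t|\ge N/8$. So it has $O(1)$ solutions. In total, the exact terms contribute $\lessapprox x^2P^{3/2}Z^6$.

*Diffuse terms.* There are $\lessapprox x^2Y^2$ tuples with $t=0$, by divisor moments. They contribute $\lessapprox R^4x^2$.

For $t\ne0$, fix a bad triple and $a,b$, and let $e$ be the gcd of the coordinates of $b\circ v$. There are $O(Y^2/|e|^2)$ values of $t$. Each allows $O(|e|^2)$ vectors $a\circ w$, and each vector allows $O(L)$ primes $q$. These terms contribute $\lessapprox x^2PZ^4R^4$. ∎

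### 5.2. Coordinates near a good vector

**Lemma 6.** *Let $v$ be good, $b\sim Z$, and $V=b\circ v$. There are $\gamma\in SL_2(\mathcal O)$ and $U_1,U_2\in[P^{1/5},P^{4/5}]$ with $U_1U_2\asymp Y$ such that*
$$\{u\in\mathcal O^2:|u_2|\le2N,\ |\det(V,u)|\le50Y\}\subset\gamma\{y\in\mathcal O^2:|y_1|\le U_1,\ |y_2|\le U_2\}.$$

*Proof.* Use the Hermitian norm $\|u\|^2=|u_2/N|^2+|\det(V,u)/Y|^2$. The linear map defining it has determinant of absolute value $\asymp1/Y$. Let $e_1\in\mathcal O^2$ be a shortest nonzero vector, of length $\lambda$. Minkowski's theorem gives $\lambda\ll Y^{-1/2}$.

For $u\ne0$, the vector $(u_1,bu_2)$ is not a witness for $v$, and $\det(v,(u_1,bu_2))=\det(V,u)$. Hence $\lambda\ge P^{-3/4}/(2Z)$.

The vector $e_1$ is primitive, so we may complete it to $\gamma=(e_1,e_2)\in SL_2(\mathcal O)$. After subtracting a multiple of $e_1$, the component of $e_2$ along $e_1$ has length $O(\lambda)$. Its orthogonal component has length $\asymp1/(Y\lambda)$. So $\|\gamma y\|\ll1$ implies $y_2\ll Y\lambda$ and $y_1\ll1/\lambda$. Finally, $P^{1/4}\ll Y\lambda\ll1/\lambda\ll ZP^{3/4}$. ∎

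### 5.3. The padded matrix

Define a matrix $T$ with rows $(v,d,p)$ and columns $(w,d',q)$. Here $v,w$ range over **all** good vectors, $d,d'\in\mathcal D$, $p\in\mathcal P_1$ and $q\in\mathcal P_2$. We do not require $p\mid v_1$ or $q\mid w_1$.

Write $d=Db$ and $d'=Da$, with $D=\gcd(d,d')\in\mathcal D$. The entry is zero unless $a,b\in\mathcal S_{k'}(Z)$. In that case it is
$$\xi(pb)\xi'(qa)\,\mathcal K(t,pb-qa),\qquad t=\det(b\circ v,a\circ w)=\frac{\det(d\circ v,d'\circ w)}D.$$

The *position* of a row is $d\circ v$. By (5.1), it is nonzero modulo $p$. For a line $\ell$ through the origin of $(\mathcal O/p)^2$, the block $(p,\ell)$ consists of the rows with prime $p$ whose position reduces into $\ell$. Column positions and blocks are defined in the same way.

**Lemma 7.** *The absolute row and column sums of $T$ are at most $P^3$. In the notation of Lemma 3, $T$ and all its submatrices satisfy the norm bounds with $B_0\ll P^2$, $B_1\ll PZ$ and $B_2\ll1$.*

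*Proof.* **The full norm.** There are $O(Z^4)$ pairs $(a,b)$. The part of $T$ belonging to one pair is a direct sum, over $D$, of copies of one matrix. The bilinear form of that matrix at vectors $F,F'$ is
$$\int_{\mathfrak m}\sum_{v,w}F_\theta(v)F'_\theta(w)\,\psi(t/Y)\mathbf e(\theta t)\,d\theta,\qquad F_\theta(v)=\sum_pF(v,p)\xi(pb)\mathbf e(-\theta pb),$$
with $F'_\theta$ defined similarly. Parseval's identity gives $\int\|F_\theta\|^2d\theta\le\|F\|^2$, and likewise for $F'$. It therefore suffices to prove
$$\big\|\big(\psi(t/Y)\mathbf e(\theta t)\big)_{v,w}\big\|\ll(Y/R)^2\qquad(\theta\in\mathfrak m),\tag{5.2}$$
since then $\|T\|\ll Z^6P^2R^{-2}\le P^2$.

Partition the slopes of $b\circ v$ and $a\circ w$ into squares of side $Y/N^2$. A nonzero entry joins slopes at distance at most $9Y/N^2$, so each square interacts with $O(1)$ squares. We may thus restrict to the rows in one square.

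Apply Lemma 6 to one of these rows. All relevant vectors then have the form $b\circ v=\gamma y$ and $a\circ w=\gamma z$ with $|y_i|,|z_i|\le U_i$, and $t=y_1z_2-y_2z_1$. The factor $\psi(t/Y)$ is a smooth function of the variables $y_i/U_i$ and $z_i/U_i$, with bounded derivatives. Fourier inversion separates it at a cost of $O(1)$. What remains is a submatrix of the tensor product of $(\mathbf e(\theta y_1z_2))$ and $(\mathbf e(-\theta y_2z_1))$.

Take $j$ as in (3.2), so that $R<|j|\le Y/R$. As $y_1$ ranges over a disc whose radius is a small constant times $|j|$, the points $\theta y_1$ are $1/(2|j|)$-separated modulo $\mathcal O$. By (T1), the first tensor factor has norm
$$\ll(1+U_1/|j|)(U_2+|j|)\ll Y/R.$$
The same holds for the second factor. This proves (5.2).

**Counting entries.** Fix a row $(v,d,p)$. The pair $(a,b)$ determines $d'=da/b$. Put $V=b\circ v$ and $W=a\circ w$. Whenever $|t|\le9Y$, the vector $W$ lies in the box of Lemma 6. We count the entries of the two kinds in (3.3).

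*(i) The row has $O(Y^2)$ exact entries.* Fix $a,b$. We have $a\mid W_1$ and $V_1W_2\equiv pb\pmod a$. Since $(pb,a)=1$, this puts $W$ in at most one class modulo $a\mathcal O^2$. The box contains $O(Y^2/Z^4)$ such vectors, and $W$ determines $q$. Now sum over $a,b$.

*(ii) The row has at most one exact entry in each column block.* Suppose two such entries have prime $q$, pairs $(a,b)$ and $(a',b')$, and positions $\mathbf w=d'\circ w$ and $\mathbf w'=d''\circ w'$. Then
$$\det(d\circ v,\mathbf w)=pd-qd',\qquad\det(d\circ v,\mathbf w')=pd-qd''.$$
These determinants are congruent and nonzero modulo $q$. The two positions lie on one line modulo $q$, so $\mathbf w\equiv\mathbf w'\pmod q$.

Since $d$ divides $bd'$ and $b'd''$, and $(d,q)=1$, there is $u\in\mathcal O^2$ with
$$d\circ u=bb'(\mathbf w-\mathbf w')/q.$$
It satisfies $|u_2|\le16Z^2N/P$ and $|\det(v,u)|=|a'b-ab'|\le8Z^2$. As $v$ is good, $u=0$. Hence $\mathbf w=\mathbf w'$ and $d'=d''$, so the two columns coincide.

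*(iii) The row has $O(Z^4P^2Y^2)$ diffuse entries, and $O(Z^4P^{8/5})$ in each column block.* The first bound counts $(a,b)$, $q$ and $W$. Within a block, and for fixed $a,b$, the vector $\gamma^{-1}W$ lies on a fixed line modulo $q$. One of its coordinates therefore determines the other modulo $q$. Since $2U_i<|q|$, it determines the other exactly. This leaves $O(P^{8/5})$ vectors.

The same counts hold with rows and columns interchanged. They give the bound for the absolute row and column sums. Applying Schur's test separately to the exact and diffuse parts gives
$$B_1\ll Y+R^4Z^3P^{4/5}\ll PZ,\qquad B_2\ll1+R^4Z^2P^{-2/5}\ll1.\qquad∎$$

### 5.4. Imposing divisibility

Call a row *active* if $v=(pm,s)$ with $m\sim M$. Call a column active if $w=(qr,n)$ with $r\sim M$. Let $F=\alpha(m)\beta'(s)$ on active rows and $F'=\alpha'(r)\beta(n)$ on active columns, both being zero elsewhere.

Let $\Theta_{\rm good}$ be the part of $\Theta_{\mathfrak m}$ with $v,w$ good. Each coprime pair $(a,b)$ occurs in $T$ with exactly $4^{-k'}|\mathcal D|$ values of $D$. Therefore
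$$F^{\mathsf t}TF'=4^{-k'}|\mathcal D|\,\Theta_{\rm good},\qquad\|F\|^2,\ \|F'\|^2\ll|\mathcal D|x^2P^2.\tag{5.3}$$

**Step 1: localization.** Put $\Delta=9Y|D_0|$, so that $\log\Delta\ll L^{1/2}$. Tile $\mathbf C$ by squares of side $\Delta/N^2$. A nonzero entry of $T$ joins positions whose slopes lie in equal or adjacent tiles.

For each tile containing the slope of an active row position, choose one such position. Divide it by the gcd of its coordinates, which has absolute value at most $\Delta$ by (5.1). Use the resulting vector as the first column of a matrix $g\in SL_2(\mathcal O)$. Reducing the second column modulo the first, we obtain
$$M/\Delta\le|g_{11}|\le\Delta M,\qquad N/\Delta\le|g_{21}|\le2N,\qquad g_{22}\ll|g_{21}|,\qquad g_{12}\ll\Delta M.\tag{5.4}$$
The matrix $g$ determines the tile, which contains $\sigma=g_{11}/g_{21}$.

If $u=gy$, then
$$y_2=-g_{21}(u_1-\sigma u_2),\qquad y_1=(u_2-g_{22}y_2)/g_{21}.\tag{5.5}$$
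So every position with slope in this tile or an adjacent one lies in $g\Omega$, where $\Omega=\{y\in\mathcal O^2:|y_1|,|y_2|\le\Delta^2\}$.

**Step 2: there are few local matrices.** Define the *pattern* of the tile by
$$\mathcal V=\{(y,d)\in\Omega\times\mathcal D:\ gy=d\circ v\text{ for some good }v\}.$$
It indexes a submatrix $T_{\mathcal V}$ of $T$, with rows $\mathcal V\times\mathcal P_1$ and columns $\mathcal V\times\mathcal P_2$. The matrix $g$ preserves determinants and permutes the lines modulo each prime. Hence $T_{\mathcal V}$ and its block partition depend only on $\mathcal V$. We label its blocks by lines in the $y$-coordinates. It has at most $n_0=\Delta^{O(1)}$ rows and columns.

We claim that only $\Delta^{O(1)}$ patterns occur. Suppose $gy=d\circ v$ with $y\in\Omega$ and $v_2\sim N$. By (5.5), the slope of $gy$ is within $\Delta^3/N^2$ of $\sigma$. If $u$ is a witness for $v$, it follows that $|du_1-\sigma u_2|\le2\Delta^3/N$. By (5.5) again, $g^{-1}(d\circ u)$ has coordinates of absolute value at most $\Delta^4$.

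Consequently $\mathcal V$ is determined by $(g_{11},g_{12})$ modulo $D_0$, together with the signs of
$$|g_{21}y_1+g_{22}y_2|^2-c,\qquad|y_1|,|y_2|\le\Delta^4,\quad c\in\{N^2,\,4N^2,\,N^2P^{-3/2}\}.$$
These are $\Delta^{O(1)}$ affine functions of the four real numbers $|g_{21}|^2$, $|g_{22}|^2$, $\Re(g_{21}\bar g_{22})$ and $\Im(g_{21}\bar g_{22})$. An arrangement of $h$ hyperplanes in $\mathbf R^4$ has $O(h^4)$ faces. This proves the claim.

**Step 3: random first rows.** Fix a pattern $\mathcal V$. For any $\mathbf g=(g_1,g_2)\in\mathcal O^2$, select at each prime of $\mathcal P_1\cup\mathcal P_2$ the line $g_1y_1+g_2y_2=0$. Select nothing at a prime dividing both $g_1$ and $g_2$. Let $S=S_{\mathcal V}(\mathbf g)$ be the restriction of $T_{\mathcal V}$ to the selected blocks.

First let $\mathbf g$ be uniform modulo the product of all these primes. The selections are independent, and each line has probability at most $P^{-2}$. Lemmas 3 and 7, with $u=L$, give $\|S\|\le c_2LZ$ outside probability $3n_0^2\exp(-L)$, for some constant $c_2\ge1$. We always have $\|S\|\ll P^2$. So, with $h=\lfloor L^{2/3}\rfloor$,
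$$\mathbb E\operatorname{tr}(SS^*)^h\le2n_0(c_2LZ)^{2h}.$$

Next let $\mathbf g$ be uniform in the box $\mathcal B=\{|g_1|,|g_2|\le\Delta^2M\}$. Expanding the trace expresses it as a linear combination of indicator functions of $\mathbf g$. By Lemma 7, the absolute values of the coefficients sum to at most $n_0P^{6h}=x^{o(1)}$. Each indicator is periodic modulo a product of at most $2h$ primes, and this product has absolute value $x^{o(1)}$. By lattice point counting, the average of the trace over $\mathcal B$ differs from the preceding expectation by $O(x^{o(1)}/M)=o(1)$.

By Markov's inequality, $\|S\|>3c_2LZ$ holds on a proportion at most $3n_09^{-h}$ of $\mathcal B$. Call $\mathbf g$ *exceptional* if this inequality holds for some pattern. By Step 2, the exceptional proportion is at most
$$\Delta^{O(1)}9^{-h}\le\exp(-L^{2/3}).$$

**Step 4: summing over tiles.** Split $F^{\mathsf t}TF'$ according to the tile of the row.

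The first row of $g$ lies in $\mathcal B$. It determines $g_{21}$ modulo $g_{11}$, and then $g_{21}$ determines $g$. By (5.4) and $M\le N$, each first row belongs to $O((\Delta N/M)^2)$ tiles. Each tile contributes $O(n_0^2)$. Hence the tiles with exceptional first row contribute
$$\ll\exp(-L^{2/3})(\Delta^2M)^4(\Delta N/M)^2n_0^2\ll x^2.$$

Consider any other tile. The first coordinate of a position $gy$ is $g_{11}y_1+g_{12}y_2$, and $(g_{11},g_{12})$ is primitive. So the active rows of this tile, and the active columns of this and the adjacent tiles, all belong to $S_{\mathcal V}(g_{11},g_{12})$. The tile thus contributes at most $3c_2LZ$ times the product of the norms of the corresponding restrictions of $F$ and $F'$.

Each column is used at most nine times. Cauchy's inequality gives
$$F^{\mathsf t}TF'\ll LZ\|F\|\|F'\|+x^2.$$
By (5.3), $\Theta_{\rm good}\ll Lx^2P^2Z$. Together with Lemma 5 and §4, this proves Proposition 4. ∎

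## 6. Prime pairs and the proof of Theorem 1

Keep the assumptions (3.1), and put
$$\mathcal A=\{pb:p\in\mathcal P,\ b\in\mathcal S_k(Z)\}.$$
We may assume that $\mathcal A$ is nonempty, so $Z\ge L^{k/8}/2$.

### 6.1. A Type II estimate

**Proposition 8.** *Let $|\xi|,|\beta|\le1$, and let $M,N\ge x^{1/5}$ with $MN\asymp x$. Put $c(y)=\sum_{mn=y,\ m\sim M,\ n\sim N}\mu(m)\beta(n)$. Then*
$$\sum_h\Big|\sum_{a\in\mathcal A}\xi(a)c(1+ah)\Big|\lessapprox x^2Z^{-1/4}.$$

*Proof.* Only $h\ll x/Y$ contribute. By Cauchy's inequality, it suffices to show that the sum of the squares is $\lessapprox x^2Y^2Z^{-1/2}$.

Expand the square. Write the two elements of $\mathcal A$ as $qea$ and $peb$, where $e,a,b\in\mathcal D$ are pairwise coprime. There are $O(Y^4/Z)$ pairs with $p=q$ or $|e|>Z^{1/2}$. By (2.1), they contribute $\lessapprox x^2Y^2/Z$.

For the other pairs, there is an $h$ with $mn=1+qeah$ and $rs=1+pebh$ if and only if
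$$pbmn-qars=pb-qa\qquad\text{and}\qquad mn\equiv1\pmod e.$$
Such an $h$ is unique. Detect the congruence by averaging $\omega(m)\omega(n)$ over the multiplicative characters $\omega$ modulo $e$. The sum over $p\ne q$ is four times the average, over all partitions $\mathcal P=\mathcal P_1\sqcup\mathcal P_2$, of the sum over $\mathcal P_1\times\mathcal P_2$.

For fixed $e$, absorb the conditions $(a,e)=(b,e)=1$ into $\xi'$ and $\xi$. Proposition 4 then applies with $Z/|e|$ in place of $Z$. The total is
$$\lessapprox\sum_{0<|e|\le Z^{1/2}}\frac{x^2P^2Z}{|e|}\ll x^2Y^2Z^{-1/2}.\qquad∎$$

### 6.2. The averaged Hardy–Littlewood formula

For nonzero $u\in\mathcal O$, put
$$\mathfrak S(u)=\frac1{\operatorname{Res}_{s=1}\zeta_K}\prod_{\mathfrak p\mid u}\Big(1-\frac1{|\mathfrak p|^2}\Big)^{-1}\prod_{\mathfrak p\nmid u}\Big(1-\frac1{(|\mathfrak p|^2-1)^2}\Big).$$
If $f\mid u$, then $\mathfrak S(u)\gg1$.

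**Theorem 3.** *Fix $A>0$, and fix $k$ sufficiently large in terms of $A$ alone. Let $1/2\le G\le x^{1/10}$, let $\mathcal G$ be any set of elements $g\sim G$, and put $H=x/(GY)$. Then*
$$\sum_{a\in\mathcal A}\Big|\sum_{g\in\mathcal G}\Big(\sum_{h\sim H}\Lambda(h)\Lambda(1+agh)-3w_K\mathfrak S(ag)H^2\Big)\Big|\ll x^2L^{-A}.$$

*Proof.* Replace the absolute values by signs $\xi(a)$. Put $U=x^{1/5}$. For $y=1+agh$, Vaughan's identity reads
$$\Lambda(y)=\sum_{\substack{\mathfrak d\mid y\\|\mathfrak d|\le U}}\mu(\mathfrak d)\log\frac{|y|^2}{|\mathfrak d|^2}-\sum_{\substack{\mathfrak{de}\mid y\\|\mathfrak d|,|\mathfrak e|\le U}}\mu(\mathfrak d)\Lambda(\mathfrak e)+\frac1{w_K}\sum_{\substack{mn=y\\|m|,|n|>U}}\mu(m)\beta(n),$$
where $\beta(n)=\sum_{\mathfrak e\mid n,\,|\mathfrak e|>U}\Lambda(\mathfrak e)\ll L$.

In the last term, combine $g$ and $h$ into one variable $h'$. Its weight is $\sum_{gh=h'}\Lambda(h)\ll L$. After dyadic subdivision, Proposition 8 bounds the contribution by $\lessapprox x^2L^{-k/32}$. The exponent hidden in $\lessapprox$ is absolute, so this suffices when $k$ is large.

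For the first two terms, fix $u=ag$. Only moduli coprime to $u$ occur. Their norms are at most $x^{4/5}\le H^{9/10}$, and their coefficients are $O(L)$. Replace $\log|y|$ by $\log|uh|+O(1/x)$, and use (T2) and partial summation. Up to an error $O(H^2L^{-A})$, the sum over $h$ is $3w_KH^2$ times
$$\sum_{\mathfrak d}\frac{\mu(\mathfrak d)}{\varphi(\mathfrak d)}\big(\lambda-\log|\mathfrak d|^2\big)-\sum_{\mathfrak e}\Lambda(\mathfrak e)\sum_{\mathfrak d}\frac{\mu(\mathfrak d)}{\varphi(\mathfrak{de})}.\tag{6.1}$$
Here $\lambda\ll L$ is independent of $\mathfrak d$, and $\mathfrak d,\mathfrak e$ run over ideals coprime to $u$ with $|\mathfrak d|,|\mathfrak e|\le U$.

Let $\mathfrak e$ be trivial or a prime power coprime to $u$. Define $J_{\mathfrak e}$ by
$$\sum_{(\mathfrak d,u)=1}\frac{\mu(\mathfrak d)\varphi(\mathfrak e)}{\varphi(\mathfrak{de})|\mathfrak d|^{2s}}=\frac{J_{\mathfrak e}(s)}{\zeta_K(1+s)}.$$
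The Euler factor of $J_{\mathfrak e}$ is $(1-|\mathfrak p|^{-2-2s})^{-1}$ at the $O(L)$ primes dividing $u$, and $1+O(|\mathfrak p|^{-4-2\Re s})$ elsewhere. So $J_{\mathfrak e}$ is holomorphic and $O(L)$ for $\Re s\ge-L^{-4/5}$.

The right side vanishes at $s=0$, and for $\mathfrak e=(1)$ its derivative there is $\mathfrak S(u)$. Perron's formula and (2.3) now show that (6.1) equals $\mathfrak S(u)+O(\exp(-L^{1/6}))$. Summing over the $O(G^2Y^2)$ pairs $(a,g)$ completes the proof. ∎

### 6.3. Proof of Theorem 1

Put $x=\sqrt X/17$, and fix any $k$ admissible in Theorem 3 with $A=3$. Take the union of the sets $\mathcal A$ over dyadic $P,Z$ satisfying (3.1). Let $\mathcal A^*$ consist of its elements with squarefree norm.

By the prime ideal theorem, the reciprocal norms in each of our two ranges of primes sum to $\log2+o(1)$. Inert primes, repeated primes and conjugate pairs contribute $o(1)$. Hence
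$$\sum_{a\in\mathcal A^*}|a|^{-2}\gg1,\qquad|a|^2\le L^{5C_0k}\quad(a\in\mathcal A^*).$$

Let $1\le G_0\le x^{1/11}$. Let $g'$ range over the nonzero elements with $|g'|\le G_0$ that have no prime factor in either range. The product of $(1-|\mathfrak p|^{-2})^{-1}$ over the two ranges is bounded, so $\sum|g'|^{-2}\gg\log(2G_0)$.

Apply Theorem 3 with $g=fg'$, and sum over the $O(L^2)$ dyadic triples $(P,Z,G)$. This gives
$$\sum_{a\in\mathcal A^*}\sum_{g'}\sum_{h\sim H}\Lambda(h)\Lambda(1+fag'h)\gg x^2\log(2G_0),$$
where $H$ depends on the dyadic triple.

Put $\pi=1+fag'h$, so that $x/2\le|\pi|\le\sqrt X$. The terms in which $|h|^2$ or $|\pi|^2$ is not a rational prime contribute $O(x^{3/2})$. Each remaining term has weight $O(L^2)$.

The rational prime $p=|\pi|^2$ determines $\pi$ up to units and conjugation. In turn, $\pi$ determines $a,g',h$ up to units: $h$ is the only prime factor of $(\pi-1)/f$ exceeding $x^{2/3}$ in absolute value, and $a$ is the part supported on our two ranges. By (1.1), we obtain $\gg X\log(2G_0)/(\log X)^2$ ordinary primes $p\le X$ with
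$$n_p=|a|^2|g'|^2|h|^2,\qquad|h|^2\text{ prime}.$$

For (a), take $G_0=1$. Then $n_p$ is squarefree with exactly $k+2$ prime factors, and $r=|a|^2\le(\log p)^{5C_0k}$. Renaming $k+2$ as $k$ proves (a).

For the lower bound in (b), take the least admissible $k$ and $G_0=I^{1/40}$. The index $|fag'|^2$ is at most $I$ once $C$ is large enough.

For the upper bound in (b), we may assume $I\le X^{1/3}$ and $p>X^{3/4}$. A Frobenius element $\pi\in\mathcal O$ then has the form $1+gh$, with $|g|^2\le I$ and $h$ prime. For fixed $g$, the standard upper bound sieve for the two forms $h$ and $1+gh$ allows $O(X/(\varphi(g)\log^2X))$ values of $h$. Finally, $\sum_{0<|g|^2\le I}1/\varphi(g)\ll\log I$. ∎

## 7. Proof of Theorem 2

We use Chen's weights as in [IJ, Lee], with one extra switched term. We sieve by prime ideals, which avoids the passage to rational moduli. Write $\mathrm N$ for the norm, and put $z=X^{1/8}$.

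The linear sieve [FI, Ch. 12] applies equally to prime ideals ordered by norm; compare [Hi]. Its upper function is $2e^\gamma/s$ for $1\le s\le3$. Its lower function is $2e^\gamma\log(s-1)/s$ for $2\le s\le4$.

Consider the elements $y=(\pi-1)/f$, where $\pi\equiv1\pmod f$ and $\mathrm N\pi\le X$ is prime. By (T2), they have level of distribution $X^{1/2-\varepsilon}$, with main term $w_K\operatorname{Li}(X)/\varphi(f\mathfrak d)$ for the multiples of $\mathfrak d$. Put
$$V(z)=\prod_{\mathrm N\mathfrak p<z,\ \mathfrak p\nmid f}\Big(1-\frac1{\mathrm N\mathfrak p-1}\Big),\qquad\mathcal M=\frac{e^\gamma}2\,\frac{w_KX}{\mathrm Nf\,\log X}\,V(z)\asymp\frac X{(\log X)^2}.$$

Fix $\vartheta$ slightly smaller than $60/121$. Among those $y$ with no prime factor of norm below $z$, define four counts:

- $W_1$ counts all of them.
- $W_2$ counts each once for every prime ideal factor of norm at most $X^{1/3}$.
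- $W_3$ counts products of three primes, exactly one of which has norm at most $X^{1/3}$.
- $W_4$ counts products of two primes, both of norm greater than $X^\vartheta$.

We may discard the $y$ with $\mathrm Ny\le X/\log^3X$, and the $O(Xz^{-1/2})$ sifted $y$ whose norm is not squarefree. Since $\mathrm Ny\le X$, at most two prime factors of $y$ have norm above $X^{1/3}$.

Each remaining $y$ has weight at most $1$ in $W_1-\frac12W_2-\frac12W_3-W_4$. Its weight is positive only if $\mathrm Ny$ is prime, or is a product $rq$ of primes with $z\le r\le X^\vartheta$. In the latter case $r\le q^{60/61}$.

Letting $\varepsilon$ tend to $0$, the linear sieve gives
$$W_1\ge(\log3-o(1))\mathcal M,\qquad W_2\le\Big(\int_{1/8}^{1/3}\frac{dv}{v(1-2v)}+o(1)\Big)\mathcal M=(\log6+o(1))\mathcal M.$$

For $W_3$ and $W_4$, let $y$ run over all elements of the prescribed shape with $\mathrm N(fy)\le(\sqrt X+1)^2$, and sieve $1+fy$. By the prime ideal theorem, the number of these $y$ is $(\kappa_i+o(1))w_KX/(\mathrm Nf\log X)$, where
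$$\kappa_3=\int_{1/8}^{1/3}\frac{\log(2-3v)}{v(1-v)}\,dv,\qquad\kappa_4=\int_\vartheta^{1/2}\frac{dv}{v(1-v)}=\log\frac{1-\vartheta}\vartheta.$$

To obtain the level of distribution, write $y=\rho y'$, where $\rho$ is a prime factor of least norm. Split $\mathrm N\rho$ into ranges $(T,(1+\varepsilon)T]$ with $z\ll T\le X^{1/2}$, and relax the size condition to $\mathrm N(fy')\le(1+\varepsilon)X/T$. This covers the set by $O_\varepsilon(\log X)$ product sets and increases its size by a factor $1+O(\varepsilon)$.

The usual bilinear Bombieri–Vinogradov argument applies to each product set; it is written out in [Lee, §4]. Expand the condition $f\rho y'\equiv-1\pmod{\mathfrak d}$ in characters, for $(\mathfrak d,f)=1$ and $\mathrm N\mathfrak d\le Q=X^{1/2-\varepsilon}$. For nontrivial conductors of norm at most $(\log X)^B$, the sum over $\rho$ saves any power of $\log X$, by (T2). For larger conductors, Cauchy's inequality and the multiplicative large sieve give the bound
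$$\sqrt X\Big(Q+\sqrt T+\sqrt{X/T}+\frac{\sqrt X}{(\log X)^B}\Big)(\log X)^{O(1)}.$$
Removing the condition $(y,\mathfrak d)=1$ from the main terms costs $X^{1+o(1)}/z$.

So the switched sequences have level $Q$. Their density is $1/\varphi(\mathfrak d)$ when $(\mathfrak d,f)=1$, and zero otherwise. Sifting to $X^{1/4}$ and using $V(X^{1/4})\sim V(z)/2$, we obtain
$$W_i\le(\kappa_i+o(1))\mathcal M\qquad(i=3,4).$$

As in [Lee], the inequality $\log u\le(u-u^{-1})/2$ for $u\ge1$ gives $\kappa_3\le\frac34\log\frac{64}{39}$. Hence
$$\log3-\tfrac12\log6-\tfrac12\kappa_3>0.0169>\tfrac1{60}>\log\tfrac{61}{60}.$$
Since $\kappa_4\to\log(61/60)$ as $\vartheta\to60/121$, we can choose $\vartheta$ so that $W_1-\frac12W_2-\frac12W_3-W_4\gg\mathcal M$. Each $p=\mathrm N\pi$ arises from $O(1)$ elements $\pi$, and $n_p=\mathrm Ny$ by (1.1). ∎

## References

[BT] J. Bourgain and L. Tzafriri, Invertibility of "large" submatrices with applications to the geometry of Banach spaces and harmonic analysis, *Israel J. Math.* 57 (1987).

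[Coj] A. C. Cojocaru, Reductions of an elliptic curve with almost prime orders, *Acta Arith.* 119 (2005).

[Col] M. D. Coleman, A zero-free region for the Hecke L-functions, *Mathematika* 37 (1990).

[FI] J. Friedlander and H. Iwaniec, *Opera de Cribro*, AMS, 2010.

[Fo] E. Fogels, Über die Ausnahmenullstelle der Heckeschen L-Funktionen, *Acta Arith.* 8 (1963).

[Hi] J. Hinz, Chen's theorem in totally real algebraic number fields, *Acta Arith.* 58 (1991).

[Hug] S. D. Hughes, Two-point Chowla and multiplicative functions at shifted primes, arXiv:2612.15815.

[Hux] M. N. Huxley, The large sieve inequality for algebraic number fields, I, *Mathematika* 15 (1968); III, *J. London Math. Soc.* (2) 3 (1971).

[IJ] H. Iwaniec and J. Jiménez Urroz, Orders of CM elliptic curves modulo $p$ with at most two primes, *Ann. Sc. Norm. Super. Pisa* (5) 9 (2010).

[J] J. Jiménez Urroz, Almost prime orders of CM elliptic curves modulo $p$, in *ANTS VIII*, Springer, 2008.

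[Ko] N. Koblitz, Primality of the number of points on an elliptic curve over a finite field, *Pacific J. Math.* 131 (1988).

[Lee] S. Lee, Divisibility estimates for Gaussian norms and almost-prime orders of a CM elliptic curve, arXiv:2610.20010.

[LL] J. Li and J. Liu, Theorem $(1+1.9)$ on the Goldbach conjecture, arXiv:2606.05224.

[MR] K. Matomäki and M. Radziwiłł, Multiplicative functions in short intervals, *Ann. of Math.* 183 (2016).

[OA] OpenAI, The Poisson–Dirichlet law for prime predecessors, preprint, 24 September 2026, github.com/openai/math.

[Si] J. H. Silverman, *Advanced Topics in the Arithmetic of Elliptic Curves*, Springer, 1994.

[Ti] E. C. Titchmarsh, *The Theory of the Riemann Zeta-Function*, 2nd ed., Oxford, 1986.

[Tr] J. A. Tropp, User-friendly tail bounds for sums of random matrices, *Found. Comput. Math.* 12 (2012).

[X] L. Xie, Almost prime orders of elliptic curves over prime power fields, arXiv:2504.18732.

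[Z] D. Zywina, A refinement of Koblitz's conjecture, *Int. J. Number Theory* 7 (2011).
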